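# Harmonic forms on coverings of aspherical manifolds far from the middle degree

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Mirrors and doubles. 3. An integral matrix with a null space. 4. Aspherical complexes of small dimension mod $p$. 5. Thickenings. 6. Proof of the main theorem.

## 1. Introduction

Let $\overline M\to M$ be the universal covering of a closed $n$-manifold, with deck group $\Gamma$. Atiyah [A] measures the square integrable harmonic $k$-forms on $\overline M$ by their $\Gamma$-dimension $b_k^{(2)}(M)$, and his index theorem gives

$$\sum_k(-1)^k\,b_k^{(2)}(M)=\chi(M).$$

An index only sees differences of null spaces. The null spaces themselves matter, however. In Vaillant's index theorem for coverings of manifolds with cylindrical ends [V], the correction terms $h^\pm_\Gamma$ come from the null space of the operator on the cross-section. For the signature operator this null space consists of the $L^2$-harmonic forms.

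The Singer conjecture [Si], [Do], [Lü, Chapter 11] predicts that, for *aspherical* $M$,

$$b_k^{(2)}(M)=0\qquad\text{for } k\ne n/2. \tag{1}$$

It holds for locally symmetric spaces, for Kähler hyperbolic manifolds [Gr], in dimension three [LL], and in dimension four [O4].

We show that (1) fails, and that it fails throughout the middle half of the degrees.

**Theorem 1.1.** *Let $n,k$ be integers with*

$$\frac n4+3\;\le\; k\;\le\;\frac{3n}4-3 .$$

*Then there is a closed aspherical smooth $n$-manifold $M$ with $b_k^{(2)}(M)>0$. The same holds for $(n,k)=(7,3)$ and $(10,4)$.*

Products of seven-dimensional examples only reach the degree $3n/7$. To get down to $n/4$ we prove a general thickening theorem. It says that, in codimension at least three, the usual requirement of twice the dimension of the complex matters only at small primes.

**Theorem 1.2.** *Let $n\ge6$, and let $X$ be a finite connected aspherical complex of dimension at most $n-3$, with fundamental group $G$. Assume that*

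$$H^i(X;\mathbb F_pG)=0\qquad\text{for all } i>\tfrac n2-1\text{ and all primes }p\le 2^n .$$

*Then $X$ is homotopy equivalent to a compact smooth $n$-manifold with boundary.*

The closest earlier results concern two variants of (1). Avramidi [Av] used rational homotopy theory and surgery to find counterexamples whose universal covering is only rationally acyclic. Avramidi, Okun and Schreve [AOS1], [AOS2] disproved the analogue of (1) for homology growth modulo odd primes. We take over their idea of choosing a complex whose top homology is invisible to the 2-primary embedding obstruction.

Chapter 2 collects what we need about reflections. The construction is due to Davis [D1], and the Mayer–Vietoris arguments follow Davis–Okun [DO1], [DO2] and Okun–Schreve [OS].

In Chapter 3 we build a matrix over an integral group ring that is the identity modulo finitely many prescribed primes but has an $L^2$-null space. That finite geometries can force abnormally small ranks over $\mathbb F_p[\Gamma]$ was discovered in [O1], [O2]; see also [O3] and [ST]. Our triangle complex is a variant of those in [O2] and [ST], with a rank count based on the lifted codes of Guo, Kopparty and Sudan [GKS]. We prove everything we need about it.

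Chapter 4 turns this matrix into an aspherical 3-complex with $b_3^{(2)}>0$ that is two-dimensional modulo the given primes. Chapter 5 proves Theorem 1.2 by desuspending the dualising spectrum of Klein [K]. Chapter 6 puts the pieces together.

The method has limits. It does not reach degrees below $n/4$ or the dimensions $5$, $6$ and $8$. The groups in our counterexamples are not residually finite, and we do not obtain metrics of nonpositive curvature.

## 2. Mirrors and doubles

We compute $L^2$-Betti numbers as $\Gamma$-dimensions of homology with coefficients in the group von Neumann algebra. We use freely the following facts from [Lü, Chapters 1 and 6]: the dimension is additive in exact sequences and unchanged under induction to a larger group, and the Künneth formula and Poincaré duality hold. For a disconnected complex, $b_j^{(2)}$ denotes the sum over the components.

### 2.1. Doubling

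Let $K$ be a finite connected complex with nonempty subcomplexes $K_i$, called *mirrors* and indexed by a finite set of *colours*. A *wall* of colour $i$ is a component of the preimage of $K_i$ in the universal covering $\widetilde K$.

**Definition 2.1.** $K$ is *admissible* if $\widetilde K$ is contractible and every nonempty family of pairwise intersecting walls has nonempty contractible intersection.

In particular the components of the mirrors are then aspherical and $\pi_1$-injective.

Fix $r\ge2$. The *$r$-fold double* $D_iK$ consists of $r$ copies of $K$ glued along $K_i$. For $j\neq i$, its mirror of colour $j$ is the union of the copies of $K_j$. We write $D_JK$ for the result of doubling successively in all colours of a set $J$. It retracts onto each copy of $K$, so these copies are $\pi_1$-injective.

**Lemma 2.2.** *If $K$ is admissible, so is $D_iK$.*

*Proof.* The universal covering of $D_iK$ is a tree of copies of $\widetilde K$, called chambers, with $r$ chambers glued along each wall of colour $i$. Hence it is contractible.

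A new wall arises from an old one by repeated reflection across the $i$-walls that it meets. It therefore lies over a subtree, and it meets each chamber of that subtree in a single old wall.

Suppose two new walls meet in some chamber, and both pass through an $i$-wall $V$ of that chamber. By admissibility they meet in $V$, and so also in the chambers beyond $V$. Thus they meet in every chamber that they have in common.

For a pairwise intersecting family of new walls, the subtrees intersect pairwise and so have a common subtree. Over it, the intersection of the family is a tree of contractible complexes glued along contractible subcomplexes. ∎

Our mirrors arise as follows. Let $L$ be the barycentric subdivision of a finite simplicial complex. It is a flag complex. Colour the barycentre of an $i$-simplex by $i$. With $S$ the vertex set of $L$, put

$$\square L=\{x\in[0,1]^S\mid \operatorname{supp}x\text{ is empty or a simplex of }L\}.$$

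This is a cone with base $\{\max_v x_v=1\}\cong L$. The base is covered by the sets $L_v=\{x_v=1\}\cong\square\operatorname{Lk}(v)$.

If $L$ is a subcomplex of a finite connected aspherical complex $K$, let $K_i$ be the disjoint union of the $L_v$ with $v$ of colour $i$. Then $K$ is admissible. Indeed, the preimage of $L$ in $\widetilde K$ is again a barycentric subdivision, so pairwise intersecting walls correspond to the vertices of a simplex, and their intersection is a cone.

We note two properties:

- $\square(L*L')=\square L\times\square L'$.
- $D_J\square L$ deformation retracts to a complex of dimension at most $|J|$. To see this, shrink the coordinates with colours outside $J$ to zero.

### 2.2. Closing up a manifold

In this section $r=2$. For admissible $K$, the Mayer–Vietoris sequence gives

$$2b_j^{(2)}(K)-b_j^{(2)}(K_i)\;\le\; b_j^{(2)}(D_iK)\;\le\; 2b_j^{(2)}(K)+b_{j-1}^{(2)}(K_i). \tag{2}$$

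Let $L$ be the barycentric subdivision of a closed PL $(m-1)$-manifold, and let $v$ be the barycentre of an $i$-simplex with $1\le i\le m-2$. Then $\operatorname{Lk}(v)=L'*L''$, where $L'$ and $L''$ are barycentrically subdivided spheres of dimensions $i-1$ and $m-2-i$. They carry the colours below and above $i$. For $i\notin J$ we get

$$D_JL_v=D_{J'}\square L'\times D_{J''}\square L'', \tag{3}$$

where $J'$ and $J''$ are the parts of $J$ below and above $i$.

**Lemma 2.3.** *Let $L$ be the barycentric subdivision of a PL triangulation of $S^{m-1}$, $m\geq1$. Then $b_j^{(2)}(D_J\square L)=0$ for all $J$ and all $j>(2m-1)/3$.*

*Proof.* The space $D_J\square L$ is a compact orientable aspherical $m$-manifold. For $m\le2$ the claim is clear. For $m=3$ it is the vanishing of $b_2^{(2)}$ and $b_3^{(2)}$, which follows from [LL] and geometrisation; see [Lü, Theorem 4.1].

Let $m\ge4$. First double in the colours of $J\cap\{0,m-1\}$. The result has homotopy dimension at most $2<(2m-1)/3$.

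Now double in the remaining colours of $J$. By (3) and induction on $m$, the mirror of colour $i$ has no $L^2$-homology above the degree

$$\frac{2i-1}{3}+\frac{2(m-1-i)-1}{3}=\frac{2m-4}{3}. \tag{4}$$

The second inequality in (2) finishes the proof. ∎

**Proposition 2.4.** *Let $N$ be a compact connected aspherical smooth manifold of dimension $n\ge4$ with nonempty boundary. There is a closed aspherical smooth $n$-manifold $M$ with*

$$b_j^{(2)}(M)\ge2^n\,b_j^{(2)}(N)\qquad\text{for all } j>(2n-4)/3.$$

*Proof.* Let $L$ be the barycentric subdivision of a smooth triangulation of $\partial N$. The sets $L_v$ are the facets of a structure of smooth manifold with corners on $N$. Hence the double $M$ in all $n$ colours is a closed smooth manifold [D1, §17], [D2, §11.1]. It is aspherical by Lemma 2.2.

Double first in the colours $0$ and $n-1$. The mirrors used in these two steps have homotopy dimension at most $1$. By (3) and Lemma 2.3, all later mirrors satisfy the bound (4) with $m=n$. Now apply the first inequality in (2) at each of the $n$ steps. ∎

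## 3. An integral matrix with a null space

The aim of this chapter is the following statement.

**Proposition 3.1.** *Let $\mathcal P$ be a nonempty finite set of primes. There are a finite connected aspherical 2-complex $Y$, with fundamental group $H$, and a square matrix $T$ over $\mathbb ZH$ such that*

$$T\equiv I \pmod p\quad\text{for all }p\in\mathcal P,\qquad \dim_H\ker T>0.$$

The null space is taken on $\ell^2$. Since $T$ is square, its dimension is the same whether $T$ acts on rows or on columns.

### 3.1. Lines in affine space

Let $p$ be a prime and $q=p^{4s}$. Write $\rho(q)$ for the $\mathbb F_p$-rank of the incidence matrix of points and affine lines in $\mathbb F_q^5$.

**Lemma 3.2** (cf. [GKS]). $\rho(q)\le(1-p^{-20})^s\,q^5$.

*Proof.* We may compute the rank over $\mathbb F_q$. The monomials $y_1^{d_1}\cdots y_5^{d_5}$ with $0\le d_i<q$ form a basis of the functions on $\mathbb F_q^5$. Divide the $4s$ digit positions in base $p$ into $s$ consecutive blocks of four. It suffices to show that a monomial sums to zero on every line if all five exponents have zero digits in a common block, say in the positions $l,\dots,l+3$.

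By Lucas' theorem, the restriction of the monomial to a parametrised line only involves powers $t^e$ with $e=e_1+\dots+e_5$, where each digit of $e_i$ is at most the corresponding digit of $d_i$. The residue of $e$ modulo $p^{l+4}$ is then smaller than $5p^l<p^{l+3}$. So the digit of $e$ in position $l+3$ is zero.

On the other hand, $\sum_t t^e\ne0$ forces $e=j(q-1)$ with $1\le j\le5$. Then $e\equiv q-j \pmod q$, and all digits of $e$ in the positions $3,\dots,4s-1$ equal $p-1$. ∎

Let $\mathcal L$ be the set of lines whose direction is one of the vectors

$$\delta(a,b)=(1,a,a^2,b,b^2),\qquad a,b\in\mathbb F_q .$$

There are $q^6$ such lines, and the first coordinate is a bijection on each of them.

Any three distinct vectors $\delta(a_i,b_i)$ are linearly independent. Indeed, after reordering and possibly exchanging the roles of $a$ and $b$, we have $a_1\ne a_2,a_3$. Applying the polynomial $(x-a_2)(x-a_3)$ to a linear relation shows that its first coefficient vanishes, and the other two vectors are independent.

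Thus $\mathcal L$ contains no triangle. The incidence graph of $\mathbb F_q^5$ and $\mathcal L$ therefore has girth at least $8$.

### 3.2. A triangle complex

Take vertices $u_a,v_a$ for $a\in\mathbb F_q$. For each $e=(a,y)\in E:=\mathbb F_q\times\mathbb F_q^5$ take an edge from $u(e)=u_a$ to $v(e)=v_{a+y_1}$, and write $y(e)=y$.

Let $\ell(e)$ be the line through $y$ with direction $\delta(a,y_1)$. The map $e\mapsto\ell(e)$ is a bijection $E\to\mathcal L$.

For each $\ell\in\mathcal L$ add a vertex $c_\ell$, and join it by an edge to every $u_a$ and every $v_a$. Fill in the triangle with apex $c_\ell$ and base $e$ whenever

$$y(e)\in\ell\quad\text{and}\quad \ell\ne\ell(e).$$

Call the resulting complex $Y_p$. Let $h_e$ be the boundary loop of the omitted triangle with apex $c_{\ell(e)}$ and base $e$.

**Lemma 3.3.**

(a) *$Y_p$ is aspherical, and every $h_e$ has infinite order.*

(b) *Over $\mathbb F_p[\pi_1Y_p]$, the $q^6\times q^6$ matrix $\operatorname{diag}(h_e-1)$ is a product $UW$, where $U$ has $2q\rho(q)$ columns.*

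*Proof.* (a) Make each triangle Euclidean, with angle $\pi/2$ at the apex and $\pi/4$ at the other two vertices. The link of $c_\ell$ is the complete bipartite graph $K_{q,q}$ with one edge removed. The link of $u_a$ or $v_a$ is a subgraph of the incidence graph above. All cycles in the links thus have length at least $2\pi$, so $Y_p$ is locally CAT(0) [BH, II.5].

Restoring an omitted triangle would preserve these girth bounds. At each corner of $h_e$, the two directions are therefore at distance at least $3\pi/2$ in the link. So $h_e$ is a closed local geodesic, and it has infinite order.

(b) Choose a maximal tree. Let $t_e$ be the group element of the edge $e$, and let $g_{\ell,i}$ be that of the edge from $c_\ell$ to a vertex $i\in\{u_a,v_a\}_a$. A filled triangle gives the relation

$$g_{\ell,u(e)}\,t_e=g_{\ell,v(e)},$$

while $h_e=g_{\ell,u(e)}\,t_e\,g_{\ell,v(e)}^{-1}$ for $\ell=\ell(e)$.

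Put $t_{i,e}=t_e$ for $i=u(e)$, put $t_{i,e}=-1$ for $i=v(e)$, and put $t_{i,e}=0$ otherwise. Factor the incidence matrix over $\mathbb F_p$ as

$$1_\ell(y)=\sum_{k=1}^{\rho(q)}\alpha_k(\ell)\beta_k(y).$$

Then

$$\sum_{i,k}\big(\alpha_k(\ell)\,g_{\ell,i}\big)\big(\beta_k(y(e))\,t_{i,e}\big)=1_\ell(y(e))\,\big(g_{\ell,u(e)}t_e-g_{\ell,v(e)}\big).$$

The right side is $(h_e-1)g_{\ell,v(e)}$ for $\ell=\ell(e)$, and zero otherwise. The sum on the left has $2q\rho(q)$ terms. Multiplying column $e$ on the right by $g_{\ell(e),v(e)}^{-1}$ gives the claim. ∎

### 3.3. Proof of Proposition 3.1

We use Higman's group

$$\langle a_j,\ j\in\mathbb Z/4\mid a_{j-1}a_j=a_j^2a_{j-1}\rangle .$$

Its generators have infinite order [Hi], and its presentation complex is aspherical [DV]. The relations can be rewritten as

$$(1+a_j-a_{j-1})(a_j-1)+(a_j^2-1)(a_{j-1}-1)=0. \tag{5}$$

For each $p\in\mathcal P$, use Lemma 3.2 to choose $q=q_p$ with

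$$\frac{2\rho(q_p)}{q_p^5}<\frac1{12\,|\mathcal P|}.$$

Let $\nu$ be a common multiple of $4$ and all the $q_p^6$. Take $\nu/4$ copies of the Higman complex, with generators $a_1,\dots,a_\nu$. For each $p$ take $\nu/q_p^6$ copies of $Y_p$, and number their distinguished loops $h_{p,1},\dots,h_{p,\nu}$. Join $a_j$ to each $h_{p,j}$ by an annulus, and add arcs to make the result $Y$ connected.

Then $Y$ is a graph of aspherical spaces with $\pi_1$-injective attaching maps. So it is aspherical, and the vertex groups embed in $H=\pi_1Y$.

Put $\Delta=\operatorname{diag}(a_j-1)$. Since $a_j$ is conjugate to $h_{p,j}$, Lemma 3.3(b) gives matrices $U_p,W_p$ over $\mathbb ZH$ with $\Delta\equiv U_pW_p \pmod p$, where $U_p$ has fewer than $\nu/(12|\mathcal P|)$ columns. By the Chinese remainder theorem, an integral linear combination $\Delta'$ of the products $U_pW_p$ satisfies

$$\Delta'\equiv\Delta\pmod p\quad(p\in\mathcal P),\qquad \dim_H\operatorname{im}\Delta'<\nu/12 .$$

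Let $S$ be the permutation matrix with $S_{j,j-1}=1$, indices being cyclic within each copy of Higman's group. Define the additive map

$$\Phi(Z)=Z-SZS^{-1}+(\Delta+2)ZS .$$

By (5), the matrix $J=I+\Phi(\Delta)$ annihilates the column $(a_j-1)_j$ belonging to each of the $\nu/4$ copies. These columns have disjoint supports, and each $a_j-1$ is injective on $\ell^2H$. Hence $\dim_H\ker J\ge\nu/4$.

Finally put

$$T=J-\Phi(\Delta')=I+\Phi(\Delta-\Delta').$$

Then $T\equiv I$ modulo each $p\in\mathcal P$, and

$$\dim_H\ker T\ \ge\ \nu/4-3\dim_H\operatorname{im}\Delta'\ >\ 0 .$$

∎

**Remark 3.4.** The image of $T$ over any finite quotient of $H$ is invertible over $\mathbb Q$. By Lück's approximation theorem [Lü, Chapter 13], $H$ is not residually finite.

## 4. Aspherical complexes of small dimension mod $p$

**Proposition 4.1.** *For every nonempty finite set $\mathcal P$ of primes there is a finite connected aspherical 3-complex $X$, with fundamental group $G$, such that*

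$$b_3^{(2)}(X)>0,\qquad H^3(X;\mathbb F_pG)=0\quad(p\in\mathcal P).$$

*Proof.* Take $Y$, $H$ and the $\nu\times\nu$ matrix $T$ from Proposition 3.1. Write $T_{ij}=\sum_gT_{ij}(g)\,g$. Wedge circles $x_1,\dots,x_\nu$ onto $Y$, and attach $\nu$ two-cells along the words

$$\prod_{j}\prod_{g}\,(g\,x_j\,g^{-1})^{T_{ij}(g)},\qquad i=1,\dots,\nu .$$

The resulting complex $Y'$ retracts onto $Y$ by collapsing the new circles. The chain complex of its $H$-covering is the direct sum of $C_*(\widetilde Y)$ and the complex $T\colon\mathbb ZH^\nu\to\mathbb ZH^\nu$ in degrees $2$ and $1$.

Replace $Y'$ and $Y$ by homotopy equivalent simplicial 2-complexes, and the retraction by a simplicial map. Pass to the mapping cylinder and subdivide barycentrically. We obtain a pair $(K,L)$ with $\dim K\le3$, $\dim L=2$ and $K\simeq Y$. Its relative chain complex over $\mathbb ZH$ is equivalent to $T$, now in degrees $3$ and $2$. Therefore

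$$\beta:=b_3^{(2)}(K,L)>0,\qquad H^*(K,L;A)=0$$

for every $\mathbb F_pH$-module $A$ with $p\in\mathcal P$.

Give $K$ the mirrors of Section 2.1, and let $X$ be its $r$-fold double in all three colours. It is aspherical by Lemma 2.2, and it consists of $r^3$ copies of $K$, each $\pi_1$-injective. Let $X_0$ be the union of the copies of $L$.

The relative (co)homology of $(X,X_0)$ is the direct sum of that of the $r^3$ copies of $(K,L)$. Since $\dim X_0=2$, it follows that $H^3(X;\mathbb F_pG)=0$.

Let $c$ be the number of 2-cells of $L$ in a subdivision in which the mirrors are subcomplexes. Each of these cells lies in a mirror, so $X_0$ has at most $cr^2$ two-cells. The exact sequence

$$H_3(X)\to H_3(X,X_0)\to H_2(X_0),$$

with coefficients in the von Neumann algebra of $G$, gives $b_3^{(2)}(X)\ge\beta r^3-cr^2$. This is positive for large $r$. ∎

The two Künneth formulas now give:

**Corollary 4.2.** *For $a\geq1$, the product $X^a$ is aspherical of dimension $3a$. It satisfies $b_{3a}^{(2)}(X^a)>0$, and $H^i(X^a;\mathbb F_p[G^a])=0$ for $i>2a$ and $p\in\mathcal P$.* ∎

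## 5. Thickenings

### 5.1. Equivariant desuspension

Spaces and spectra with $G$-action are understood in the Borel sense: a $G$-map is an equivalence if the underlying map is one. A based $G$-space or a $G$-spectrum is *finite free* if it is built from the base point with finitely many cells $G_+\wedge D^j$.

We use the Goodwillie tower of $\Sigma^\infty\Omega^\infty$; see [G], [AK]. For a spectrum $\mathcal Y$ with $\pi_j\mathcal Y=0$ for $j\le0$, this is a natural tower under $\Sigma^\infty\Omega^\infty\mathcal Y$ with the following properties:

- The map to the first stage is the evaluation $\Sigma^\infty\Omega^\infty\mathcal Y\to\mathcal Y$.
- The $w$-th layer is $\mathbb D_w\mathcal Y=(\mathcal Y^{\wedge w})_{h\Sigma_w}$.
- The fibre of the map to the $w$-th stage is $w$-connected.

Let $\mathcal W(\mathcal Y)$ be the fibre of the evaluation. In degrees at most $n$, its homology has a natural finite filtration whose quotients are subquotients of the $H_*(\mathbb D_w\mathcal Y)$, $2\le w\le n$.

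**Proposition 5.1.** *Let $n\ge6$, and let $\mathcal E$ be a finite free $G$-spectrum with cells in dimensions $2,\dots,n-1$. Assume that $H_j(\mathcal E;\mathbb F_p)=0$ for $j<n/2$ and all primes $p\le2^n$. Then $\mathcal E\simeq\Sigma^\infty F$ for a simply connected finite free based $G$-complex $F$.*

*Proof.* Let $R$ be obtained from $\mathbb Z$ by inverting the primes $p\le2^n$, and let $\mathcal E_R$ be the localisation of $\mathcal E$. Put $Q=\Omega^\infty\mathcal E$ and $Q_R=\Omega^\infty\mathcal E_R$.

*Step 1: away from the small primes.* Put $\mathcal Y=\Sigma^{-1}\mathcal E_R$ and $P=\Omega^\infty\mathcal Y$. Let $\psi\colon P\to P$ be induced by multiplication by $2$ on $\mathcal Y$.

For $w\le n$ the number $w!$ is a unit in $R$, so $H_*(\mathbb D_w\mathcal Y)=H_*(\mathcal Y^{\wedge w})_{\Sigma_w}$. Multiplication by $2$ on $\mathcal Y$ induces multiplication by $2^w$ on this group. Consider the polynomial

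$$\varphi(x)=\prod_{w=2}^n(x-2^w)=\sum_ia_ix^i .$$

The operator $\varphi(\psi_*)$ annihilates $H_j(\mathcal W(\mathcal Y))$ for $j\le n$. On $H_*(\mathcal Y)$ it acts by $u=\varphi(2)$, which is a unit in $R$.

Using the suspension coordinate to add maps, form the $G$-map

$$f=\sum_ia_i\,\Sigma\psi^i\colon\Sigma P\to\Sigma P .$$

Let $B_R$ be the mapping telescope of $f$. It is simply connected. Its reduced homology groups are $R$-modules, and hence so are its homotopy groups.

The canonical map $\sigma\colon\Sigma P\to Q_R$ satisfies $\sigma f\simeq u\sigma$ equivariantly. So the maps $u^{-j}\sigma$ on the stages of the telescope assemble to a $G$-map $B_R\to Q_R$. Direct limits are exact, and the homology of $\mathcal W(\mathcal Y)$ dies in the limit in degrees at most $n$. The adjoint $\Sigma^\infty B_R\to\mathcal E_R$ is therefore an isomorphism on $H_j$ for $j\le n+1$.

*Step 2: at the small primes.* Let $B$ be the homotopy pullback of

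$$B_R\longrightarrow Q_R\longleftarrow Q .$$

The map $B_R\to Q_R$ is an isomorphism on $\pi_2$. So its fibre is simply connected, and the homotopy groups of the fibre are $R$-modules. It follows that:

- $B$ is simply connected;
- $B\to B_R$ is an $R$-localisation;
- $B\to Q$ is an isomorphism on mod $p$ homology for $p\le2^n$.

Let $\mathcal R$ be the fibre of $\Sigma^\infty B\to\mathcal E$. By Step 1, $H_j(\mathcal R)\otimes R=0$ for $j\le n$.

For $p\le2^n$, the mod $p$ homology of $\mathcal R$ is that of $\mathcal W(\mathcal E)$. By hypothesis, $\mathbb D_w\mathcal E$ has no mod $p$ homology below degree $wn/2$. Thus $H_j(\mathcal R;\mathbb F_p)=0$ for $j\le n-1$, and $H_j(\mathcal R)$ has no $p$-torsion for $j\le n-2$. Together these give

$$H_j(\mathcal R)=0\qquad\text{for } j\le n-2. \tag{6}$$

*Step 3: attaching cells.* We construct simply connected finite free complexes $F_j$ of dimension at most $j$, with $G$-maps $F_j\to B$, such that the cofibre $\mathcal C_j$ of $\Sigma^\infty F_j\to\mathcal E$ is $j$-connected. Start with $F_1=*$.

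Let $2\le j\le n-1$ and suppose $F_{j-1}$ is given. There is an exact sequence

$$H_i(\mathcal R)\to H_i(B,F_{j-1})\to H_i(\mathcal C_{j-1})\to H_{i-1}(\mathcal R).$$

By (6) and the Hurewicz theorem, the pair $(B,F_{j-1})$ is $(j-1)$-connected, and $\pi_j(B,F_{j-1})$ maps onto $H_j(\mathcal C_{j-1})$. This last module is the lowest homology of a finite free $\mathbb ZG$-complex, so it is finitely generated. Attach free $j$-cells along lifts of generators to obtain $F_j$.

In the last step, $\mathcal C_{n-2}$ has cells of dimension at most $n-1$ and homology only in degree $n-1$. This homology is therefore stably free. After wedging trivially mapped copies of $G_+\wedge S^{n-2}$ onto $F_{n-2}$, it is free. Attach the last cells along a basis. Then $\mathcal C_{n-1}$ is contractible, and $F=F_{n-1}$ is as required. ∎

### 5.2. Proof of Theorem 1.2

We may assume that $X$ is simplicial, of dimension $d\le n-3$. For large $r$, let $N_0\subset\mathbb R^{n+r}$ be a smooth regular neighbourhood of $X$. Put

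$$\mathcal E=\Sigma^{-r-1}\Sigma^\infty\big(\widetilde N_0/\partial\widetilde N_0\big).$$

The dual handle decomposition shows that $\mathcal E$ is finite free, with cells in dimensions $n-1-d,\dots,n-1$. Poincaré duality in $N_0$ gives

$$H_j(\mathcal E;\mathbb F_p)\cong H^{n-1-j}(X;\mathbb F_pG).$$

So Proposition 5.1 applies, and $\mathcal E\simeq\Sigma^\infty F$.

Let $Z=\widetilde X\times_GF$. This space has the homotopy type of a finite complex, and the projection $Z\to X$ is an isomorphism on $\pi_1$. Regard the projection as an inclusion. Since $\widetilde X$ is contractible, $\widetilde X/\widetilde Z\simeq\Sigma F$ equivariantly. Hence

$$\Sigma^\infty(\widetilde X/\widetilde Z)\simeq\Sigma^{-r}\Sigma^\infty(\widetilde N_0/\partial\widetilde N_0). \tag{7}$$

Pass to orbits. The collapse map $S^{n+r}\to N_0/\partial N_0$ then defines a stable homotopy class $\xi\in\pi_n^s(X/Z)$. Let $[X]\in H_n(X,Z)$ be its Hurewicz image.

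For a $\mathbb ZG$-module $A$ we have $H^*(X;A)=H^*(G;A)$. The cap product of these groups with the homology of $(X,Z)$ depends only on the chain homotopy type of the $\mathbb ZG$-complex $C_*(\widetilde X,\widetilde Z)$. By (7) and duality in $N_0$, the map

$$\cap[X]\colon H^j(X;A)\to H_{n-j}(X,Z;A)$$

is an isomorphism.

The chain complexes are finite and free, so the transposed map $H^j(X,Z;A)\to H_{n-j}(X;A)$ is an isomorphism too. Since $\pi_1Z=G$, the five lemma gives duality for $Z$ with all local coefficients. Thus $(X,Z)$ is a Poincaré pair of dimension $n$.

Transversality applied to $\xi$ gives a degree one normal map from a smooth manifold with boundary to $(X,Z)$. Wall's $\pi$–$\pi$ theorem [W, Theorem 3.3], in its version for homotopy equivalences, says that such a map is normally bordant to a homotopy equivalence of pairs when $n\ge6$ and $\pi_1Z\cong\pi_1X$. This gives the required manifold. ∎

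### 5.3. Dimension seven

One case just outside the range of Theorem 1.2 can be treated with the Whitney trick.

**Proposition 5.2.** *Let $X$ be a finite connected 4-complex with torsion-free fundamental group $G$ and $H^4(X;\mathbb F_2G)=0$. Then $X$ is homotopy equivalent to a compact smooth 7-manifold.*

*Proof.* By general position, build a spin 6-manifold $V\simeq X^{(3)}$ with one handle for each cell. The spin condition ensures that the attaching 2-spheres have trivial normal bundles. Put $N_0=V\times[-1,1]$.

The pair $(N_0,\partial N_0)$ is 3-connected. So the attaching maps of the 4-cells lift to classes $x_i\in\pi_3(\partial N_0)$. The lifts are unique up to $\mathbb ZG$-combinations of the belt spheres $\beta_k$ of the 3-handles.

Let $\lambda$ be the skew-hermitian intersection form of the 6-manifold $\partial N_0$, and let $A$ be the boundary matrix of the 4-cells. With suitable orientations,

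$$\lambda(\beta_k,\beta_l)=0,\qquad\lambda(x_i,\beta_k)=A_{ik}.$$

Put $\Lambda=(\lambda(x_i,x_j))$. Replacing $x$ by $x+B\beta$ replaces $\Lambda$ by $\Lambda+AB^*-BA^*$. We claim that $\Lambda$ can be made zero in this way.

Write $\equiv$ for congruence modulo matrices of the form $AB_1+B_2A^*$. The reflection in the interval is homotopic to the identity of $N_0$ and reverses the orientation of $\partial N_0$. It carries $x$ to another system of lifts, whose matrix is $-\Lambda$. Hence $2\Lambda\equiv0$.

The hypothesis gives matrices $C,C'$ with $I=AC'+2C$. Therefore

$$\Xi\equiv2C\Xi\equiv2\Xi C^*\qquad\text{for every }\Xi .$$

We can also cancel a factor $2$. If $2\Xi=AB_1+B_2A^*$, then

$$\Xi\equiv2\Xi C^*\equiv B_2A^*C^*\equiv CB_2(2CA)^*=CB_2(I-C'A)^*A^*\equiv0 .$$

In particular $\Lambda\equiv0$.

As $G$ has no involutions, we can write $\Lambda=\Psi-\Psi^*$, and then $\Psi\equiv\Psi^*$. For $\Xi=C\Psi$ we have $2(\Xi+\Xi^*)\equiv2\Psi$, and hence

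$$\Psi=\Xi+\Xi^*+AB_1+B_2A^*$$

for some $B_1,B_2$. This gives $\Lambda=AB^*-BA^*$ with $B=B_1^*-B_2$, and the claim follows.

Now let $\Lambda=0$. Again because $G$ has no involutions, the self-intersection invariants of the $x_i$ are supported at the identity element. They can be removed by introducing local double points. The Whitney trick then represents the $x_i$ by disjoint embedded 3-spheres [W, Theorem 5.2]. Their normal bundles are trivial because $\pi_2SO(3)=0$. Attaching 4-handles along them gives a manifold homotopy equivalent to $X$. ∎

## 6. Proof of the main theorem

Fix $a\ge2$, and let $n'=4a+2$. If $a\ge3$, we also allow $n'=4a+3$. Take $X$ from Proposition 4.1, with $\mathcal P$ the set of primes up to $2^{n'}$.

By Corollary 4.2 and Theorem 1.2, the product $X^a$ is homotopy equivalent to a compact smooth $n'$-manifold $N$. This manifold is aspherical and has $b_{3a}^{(2)}(N)>0$.

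In both cases $3a>(2n'-4)/3$. So Proposition 2.4 gives a closed aspherical smooth $n'$-manifold with $b_{3a}^{(2)}>0$. By Poincaré duality, the pairs

$$(4a+2,\ a+2)\quad(a\ge2),\qquad\qquad(4a+3,\ a+3)\quad(a\ge3)$$

occur as $(n,k)$. The first of these is $(10,4)$.

Next take $\mathcal P=\{2\}$, and multiply $X$ by a wedge of two circles. The product is an aspherical 4-complex with $b_4^{(2)}>0$, and it satisfies the hypotheses of Proposition 5.2. Since $4>10/3$, Proposition 2.4 gives a closed aspherical smooth 7-manifold with $b_3^{(2)}=b_4^{(2)}>0$.

Multiplying by a closed surface of genus two replaces $(n,k)$ by $(n+2,k+1)$. Let $n,k$ be as in the theorem. By duality we may assume that $x=n-2k\ge0$. There are four cases.

- If $x=0$, take a product of surfaces.
- If $x=1$, multiply the 7-manifold by $k-3$ surfaces.
- If $x\ge2$ is even, take $a=x/2+1$ in the first family. Multiply by $2k-(n+6)/2$ surfaces.
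- If $x\ge3$ is odd, take $a=(x+3)/2$ in the second family. Multiply by $2k-(n+9)/2$ surfaces.

The numbers of surfaces are nonnegative because $k\ge n/4+3$. This proves Theorem 1.1. ∎

Davis and Okun [DO1] conjectured that a group with $b_d^{(2)}\ne0$ cannot act properly on a contractible manifold of dimension less than $2d$. The manifolds $N$ above show that this bound is wrong by a linear factor.

**Corollary 6.1.** *For every $a\ge2$ there is a group with a finite classifying space and $b_{3a}^{(2)}>0$ that acts freely, properly and cocompactly on a contractible manifold with boundary of dimension $4a+2$.* ∎

## References

[A] M. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976).

[AK] S. Ahearn, N. Kuhn, *Product and other fine structure in polynomial resolutions of mapping spaces*, Algebr. Geom. Topol. 2 (2002).

[Av] G. Avramidi, *Rational manifold models for duality groups*, Geom. Funct. Anal. 28 (2018).

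[AOS1] G. Avramidi, B. Okun, K. Schreve, *Mod p and torsion homology growth in nonpositive curvature*, Invent. Math. 226 (2021).

[AOS2] G. Avramidi, B. Okun, K. Schreve, *Homology growth, hyperbolization, and fibering*, Geom. Topol. 28 (2024).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[D1] M. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983).

[D2] M. Davis, *The geometry and topology of Coxeter groups*, Princeton, 2008.

[DO1] M. Davis, B. Okun, *Vanishing theorems and conjectures for the ℓ²-homology of right-angled Coxeter groups*, Geom. Topol. 5 (2001).

[DO2] M. Davis, B. Okun, *ℓ²-homology of right-angled Coxeter groups based on barycentric subdivisions*, Topology Appl. 140 (2004).

[Do] J. Dodziuk, *L² harmonic forms on rotationally symmetric Riemannian manifolds*, Proc. Amer. Math. Soc. 77 (1979).

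[DV] E. Dyer, A. Vasquez, *Some small aspherical spaces*, J. Austral. Math. Soc. 16 (1973).

[G] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

[Gr] M. Gromov, *Kähler hyperbolicity and L₂-Hodge theory*, J. Differential Geom. 33 (1991).

[GKS] A. Guo, S. Kopparty, M. Sudan, *New affine-invariant codes from lifting*, ITCS 2013.

[Hi] G. Higman, *A finitely generated infinite simple group*, J. London Math. Soc. 26 (1951).

[K] J. Klein, *The dualizing spectrum of a topological group*, Math. Ann. 319 (2001).

[LL] J. Lott, W. Lück, *L²-topological invariants of 3-manifolds*, Invent. Math. 120 (1995).

[Lü] W. Lück, *L²-invariants: theory and applications to geometry and K-theory*, Springer, 2002.

[O1] OpenAI, *A counterexample to Kaplansky's direct-finiteness conjecture in characteristic two*, preprint, 2026.

[O2] OpenAI, *A torsion-free hyperbolic group that is not residually finite*, preprint, 2026.

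[O3] OpenAI, *A counterexample to the group-ring determinant conjecture*, preprint, 2026.

[O4] OpenAI, *The Singer conjecture in dimension four*, preprint, 2026.

[OS] B. Okun, K. Schreve, *The L²-(co)homology of groups with hierarchies*, Algebr. Geom. Topol. 16 (2016).

[Si] I. Singer, *Some remarks on operator theory and index theory*, Lecture Notes in Math. 575 (1977).

[ST] H. Sandhu, A. Thom, *An example of a non-sofic hyperbolic group*, arXiv:2610.24836.

[V] B. Vaillant, *Index theory for coverings*, arXiv:0806.4043.

[W] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.
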